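\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{corE}{Corollary E}

\title[Log discrepancies without resolution]{Log discrepancies without resolution of singularities}
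\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any positive characteristic and any dimension, finitely many
divisors suffice to decide at which points a pair is log canonical or klt. In
particular, log canonical thresholds are rational and are computed by divisors.
More precisely, the values of valuations on finitely many rational functions,
together with upper bounds for their log discrepancies, fill a finite union of
rational polyhedral cones. It follows that the log canonical and klt loci are open,
that multiplier ideals are coherent, and that Izumi's inequality holds on klt
singularities with a constant proportional to the log discrepancy. The proof rests
on a maximum principle for the Cartier operator and on Lipschitz estimates along
the Berkovich line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

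\section*{Introduction}

Let $X$ be a normal variety over an algebraically closed field $k$ of characteristic
$p>0$, and let $\Delta$ be a $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier.
A prime divisor $E$ over $X$ has a log discrepancy $A_{X,\Delta}(E)$ and a center
$c_X(E)$, which we view as a closed subvariety of $X$. Given nonzero ideals
$\fa_1,\dots,\fa_s\subset\cO_X$ and $\lambda\in\R^s$, put
\[
a_\lambda(E):=A_{X,\Delta}(E)-\sum_i\lambda_i\ord_E(\fa_i).
\]
The triple $(X,\Delta,\fa^\lambda)$ is \emph{log canonical} (lc) at a closed point
$\xi$ if $a_\lambda(E)\ge0$ whenever $\xi\in c_X(E)$. It is \emph{klt} at $\xi$ if
all these inequalities are strict. When $(X,\Delta)$ is lc at $\xi$, the \emph{log
canonical threshold} of a nonzero ideal $\fa$ is
\[
\lct_\xi(\fa):=\inf\left\{\frac{A_{X,\Delta}(E)}{\ord_E(\fa)}\ \middle|\
\xi\in c_X(E),\ \ord_E(\fa)>0\right\}.
\]

These definitions involve infinitely many divisors. A log resolution reduces them to
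finitely many, namely the vertices of its dual complex. Dual complexes are also the
setting for the Lipschitz form of Izumi's Theorem due to Boucksom, Favre and
Jonsson~\cite{BFJ}. Their estimates hold in every characteristic, but they start from
a simple normal crossing model. In characteristic $p$ such models are available in
dimension at most three~\cite{CP}. Our aim is to obtain the finiteness without them.

\begin{thmA}
There is a finite set $\cE$ of prime divisors over $X$ with the following property.
For every $\lambda\in\R^s$ and every closed point $\xi\in X$, the triple
$(X,\Delta,\fa^\lambda)$ is lc (resp.\ klt) at $\xi$ if and only if
$a_\lambda(E)\ge0$ (resp.\ $>0$) for all $E\in\cE$ with $\xi\in c_X(E)$.

In particular, if $(X,\Delta)$ is lc at $\xi$ and $0\ne\fa\subset\fm_\xi$, then
$\lct_\xi(\fa)$ is a rational number and is computed by a divisor.
\end{thmA}

To our knowledge, the last assertion was open even for a polynomial on $\mathbf A^n$
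with $n\ge4$. On smooth varieties, Zhu~\cite{Zhu} described the threshold in terms
of jet schemes and proved that it is positive. Canton~\cite{Can} showed by compactness
that it is computed by a real valuation, but his argument does not tell whether this
valuation can be taken divisorial. Ishii~\cite{Ish} studies the threshold by lifting
to characteristic zero, with unconditional results up to dimension three. The
$F$-pure threshold is known to be rational~\cite{BMS}, but it is a different
invariant. Proofs of resolution in all dimensions have been
announced~\cite{Hu,Tian}; nothing below depends on them.

\medskip
We deduce Theorem~A from a birational statement. Let $K$ be a function field of
dimension $n$ over $k$ and $\omega$ a nonzero rational $n$-form. The function
$A_\omega(\ord_E):=1+\ord_E(\omega)$ has a natural extension to all real valuations
of $K/k$, with values in $\R\cup\{\infty\}$; see~\S\ref{Scartier}.

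\begin{thmB}
For any $h_1,\dots,h_m\in K^\times$, the set
\[
\cP:=\{(a,v(h_1),\dots,v(h_m))\in\R^{m+1}\mid v\text{ a valuation of }K/k,\
a\ge A_\omega(v)\}
\]
is a finite union of rational polyhedral cones. Every rational point of $\cP$ comes
from a valuation that is divisorial or trivial.
\end{thmB}

If one forgets the first coordinate, one recovers the polyhedrality of tropical
varieties, due to Bieri and Groves~\cite{BG}. Theorem~B is the part of the theory of
dual complexes that controls log discrepancies. Our proof also bounds the complexity
of $\cP$ in terms of degrees, see Theorem~\ref{Tprecise}. Here are some applications.

\begin{corC}
The lc locus and the klt locus of $(X,\Delta,\fa^\lambda)$ are open. On the lc locus
of $(X,\Delta)$, the function $\xi\mapsto\lct_\xi(\fa)$ is lower semicontinuous and
takes finitely many values. Polynomials over $k$ of bounded degree, in a given number
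of variables, have only finitely many log canonical thresholds.
\end{corC}

Define the multiplier ideal sheaf $\cJ=\cJ(X,\Delta,\fa^\lambda)$ by letting $\cJ(U)$
consist of the $f\in\cO_X(U)$ such that $\ord_E(f)+a_\lambda(E)>0$ for all $E$ over
$U$.

\begin{corD}
The sheaf $\cJ(X,\Delta,\fa^\lambda)$ is coherent.
\end{corD}

Canton~\cite{Can} proved coherence on strongly $F$-regular schemes. The last
application is to Izumi's inequality itself; in characteristic zero it is due to
Li~\cite{Li}. We write $\ord_0(f):=\max\{j\mid f\in\fm_0^j\}$.

\begin{corE}
If $(X,\Delta)$ is klt at a closed point $0$, there exists $B>0$ such that
\[
\ord_E(f)\le B\,A_{X,\Delta}(E)\,\ord_0(f)
\]
for all $f\in\cO_{X,0}$ and all $E$ with $c_X(E)=\{0\}$.
\end{corE}

\medskip
The proof of Theorem~B starts from a formula of Cascini, Musta\c{t}\u{a} and Schwede,
developed in~\cite{Can}, which expresses the log discrepancy as the norm of the
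Cartier operator. This norm makes sense for any multiplicative filtration. We prove
a maximum principle: if a filtration has log discrepancy at most $a$, then its
homogenization is an infimum of valuations of log discrepancy at most $a$. We can
therefore move valuations, with control on their log discrepancies, by performing
simple operations on filtrations.

We then adjoin the coordinates of $K$ one at a time. At each step, minimizing along
fibers produces a function $\Psi$ on a Berkovich line over a discretely or trivially
valued field. By induction, the slopes of $\Psi$ have bounded denominators. A
comparison of volumes yields a one-sided Lipschitz estimate for $\Psi$ along the
segment defined by a polynomial $Q$, with a constant that tends to zero as
$\deg Q\to\infty$. The two facts together force $\Psi$ to be monotone on segments of
large degree. Hence its minimum is attained at a point of bounded complexity.

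Several ingredients come from elsewhere. Degree bounds for the Cartier operator
underlie~\cite{BMS,Bli}. The filtration $v_s$ of~\S\ref{Srelax} is a geodesic of the
kind used in~\cite{XZ}. Detecting piecewise linearity through integrality, and
arguing along Berkovich lines, are ideas from the work of Kedlaya~\cite{Ked,KT}.
We do not obtain resolution or local uniformization, and we prove nothing about
minimal log discrepancies or mixed characteristic.

\medskip
Section~\ref{Sback} collects background material and \S\ref{Sfilt} develops the
operations on filtrations. Theorem~B is proved in~\S\ref{Sproof}, and the remaining
results are derived from it in~\S\ref{Scons}.

\section{Background}\label{Sback}

Throughout, $K$ is a function field of dimension $n\ge1$ over $k$. Valuations are
real-valued and trivial on $k$, and the trivial valuation is allowed. Sets of
valuations carry the topology of pointwise convergence. A valuation of a function
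field is \emph{$\Q$-divisorial} if it is trivial or equal to $t\ord_E$ with
$t\in\Q_{>0}$. By a theorem of Zariski~\cite[Lemma~2.45]{KM}, these are the Abhyankar
valuations with values in $\Q$. Their extensions to finite field extensions are
again $\Q$-divisorial.

\subsection{Log discrepancies and the Cartier operator}\label{Scartier}
Fix a separating transcendence basis $x_1,\dots,x_n$ of $K/k$, and put
$dx:=dx_1\wedge\dots\wedge dx_n$ and $\theta:=(p-1,\dots,p-1)$. Each $f\in K$ is
uniquely a sum $\sum_{0\le\beta\le\theta}x^\beta f_\beta^p$, and we set
$Cf:=f_\theta$. Then
\[
C(g^pf)=g\,Cf\qquad\text{and}\qquad f_\beta=C(x^{\theta-\beta}f).
\]
The map $f\,dx\mapsto(Cf)\,dx$ is the Cartier operator, and does not depend on the
basis. For a valuation $v$ of $K$ define
\begin{equation}\label{eA}
A(v):=\frac1{p-1}\sup_{Cf\ne0}\bigl(v(f)-p\,v(Cf)\bigr),\qquad
A_\omega(v):=A(v)+v(\omega/dx).
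\end{equation}
The function $A_\omega$ can be written in terms of $\omega$ and the Cartier operator
alone, so it is independent of the basis.

To compute $A_\omega(\ord_E)$, take for $x_1,\dots,x_n$ coordinates at a general
point of $E=\{x_1=0\}$. Then $\ord_E(f)=\min_\beta(\beta_1+p\ord_E f_\beta)$, so
$A(\ord_E)=1$ and $A_\omega(\ord_E)=1+\ord_E(\omega)$. In particular, if $v$ is
$\Q$-divisorial, then $A(v)$ lies in the value group of $v$.

\subsection{Charts}
A \emph{chart} is a finite family $H$ in $K^\times$, containing $x_1,\dots,x_n$, such
that $R_0:=k[h^{\pm1}\mid h\in H]$ has fraction field $K$ and is \'etale over
$k[x_1,\dots,x_n]$. Any finite family in $K^\times$ is contained in a chart.

If $R$ is a localization of $R_0$, then $R=\bigoplus_\beta x^\beta R^p$, so
$C(R)\subset R$. Moreover,
\begin{equation}\label{esimple}
\text{a proper ideal $I\subset R$ with $C(I)\subset I$ is zero.}
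\end{equation}
Indeed, $f\in I$ implies that all $f_\beta$ lie in $I$, so $I\subset I^2$.

For $0\le j\le n$ put $F_j:=k(x_1,\dots,x_j)$ and $R_j:=F_j\cdot R_0$. For $f\in R_j$,
let $\deg f$ be the least degree of a polynomial over $F_j$ in the generators
$h^{\pm1}$ that represents $f$. We say that the chart has \emph{complexity at most
$\kappa$} if $|H|\le\kappa$ and, for all $j$, all $f\in R_j$ and all real $m\ge1$,
\begin{equation}\label{edeg}
\deg Cf\le\frac{\deg f}p+\kappa,\qquad
\dim_{F_j}\{f\mid\deg f\le m\}\le\kappa\,m^{n-j}.
\end{equation}

\begin{lem}\label{Lchart}
Every chart has finite complexity. If $H$ has complexity at most $\kappa$ and
$0\ne g\in R_j$, then $R_j[g^{-1}]$, with the additional generators $g^{\pm1}$,
satisfies~\eqref{edeg} with a constant depending only on $p$, $n$, $\kappa$ and
$\deg g$.
\end{lem}

\begin{proof}
Write a monomial in the generators as $M_1^pM_2$, where all exponents in $M_2$ are
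less than $p$. For $c\in F_j$ we have $C(cM_1^pM_2)=M_1C(cM_2)$, and $C(cM_2)$ lies
in the $F_j$-span of the finitely many elements $C(x^\beta M_2)$. This gives the first
bound in~\eqref{edeg}. The second holds because $\dim R_j=n-j$.

For $R_j[g^{-1}]$, write $C(cM_2)=g^{-1}C(cM_2g^p)$, where $M_2g^p$ is an element of
$R_j$ of bounded degree. Also, multiplication by $g^m$ maps the elements of degree at
most $m$ in $R_j[g^{-1}]$ to elements of degree at most $(1+2\deg g)m$ in $R_j$.
\end{proof}

\subsection{Valuations on the affine line}
Let $F$ be a field with a valuation $u_0$ whose value group $\Gamma_0$ is a cyclic
subgroup of $\Q$, possibly zero, and let $\hat F$ be its completion. Denote by $\cT$
the set of valuations of $F(x)$ that extend $u_0$ and are bounded above on the monic
polynomials of each given degree. This is the Berkovich affine line over $\hat F$
with its rigid points removed. Write $u\le u'$ if $u(P)\le u'(P)$ for all $P\in F[x]$.

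A \emph{key} is a monic polynomial $Q\in F[x]$ that is irreducible over $\hat F$.
Let $u_Q$ be the valuation of the field $\hat F[x]/(Q)$. Its value group $\Gamma_Q$
contains $\Gamma_0$ with index at most $\deg Q$. We use the following standard
description of $\cT$; see~\cite{Mac}, \cite[Ch.~4]{Rut} and~\cite[\S3]{Jon}.

\begin{itemize}
\item[(T1)] For a key $Q$ and $t\in\R$, the disc $\{u\mid u(Q)\ge t\}$ has a least
element $u_{Q,t}$, and $u_{Q,t}(Q)=t$. The points below $u_{Q,t}$ are the $u_{Q,t'}$
with $t'\le t$. If $u_i(Q)\to t$ and $u_i(Q)\ne t$, then $u_i\to u_{Q,t}$.
\item[(T2)] The points below a given point form a totally ordered set. Let $q(u)$ be
the least degree of a key $Q$ such that $u=u_{Q,t}$ for some $t$, and $q(u)=\infty$ if
there is none. The function $q$ is nondecreasing. A point with $q(u)=\infty$ is an
increasing limit of points $u_{Q_i,t_i}$ with $t_i\in\Q$ and
$q(u_{Q_i,t_i})\to\infty$.
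\item[(T3)] For each key $Q$ there is $t_Q\in\Q\cup\{-\infty\}$, finite exactly when
$\deg Q>1$, such that $q(u_{Q,t})=\deg Q$ if and only if $t>t_Q$. For $t\ge t_Q$ and
polynomials $a_l$ of degree less than $\deg Q$,
\[
u_{Q,t}\Bigl(\sum_la_lQ^l\Bigr)=\min_l\bigl(u_Q(a_l)+lt\bigr).
\]
\end{itemize}

The points $u_{Q,t}$ with $t\in\Q$ will be called \emph{rational}. They are
$\Q$-divisorial when $u_0$ is.

\begin{lem}\label{Lizumi}
Let $F=F_j$ and $x=x_{j+1}$, where $j<n$. If $w$ is a valuation of $K$ extending $u_0$
with $A(w)<\infty$, then the restriction of $w$ to $F(x)$ lies in $\cT$.
\end{lem}

\begin{proof}
Let $G$ be the Gauss valuation on $F[x]$. Write a nonzero $P\in F[x]$ as
$\sum x^\beta P_\beta^p$. Then $P_\beta\in F[x]$ and $\deg_xP_\beta\le(\deg_xP)/p$.
There is a constant $b$, independent of $P$, such that $pG(P_\beta)\le G(P)+b$ for
some $\beta$ and, by~\eqref{eA}, $p\,w(P_\beta)\ge w(P)-b$ for all $\beta$. Hence
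$(w-G)(P)\le p(w-G)(P_\beta)+2b$ for some $\beta$. Since $w=G$ on $F$, induction shows
that $w-G$ is bounded above in each degree. Finally, $G\le0$ on monic polynomials.
\end{proof}

\subsection{Integral Lipschitz functions}
The next lemma is a variant of the criteria in~\cite{KT}.

\begin{lem}\label{Lint}
Let $\rho$ be a positively homogeneous function on an open cone $\Omega\subset\R^m$
that takes integer values on $\Omega\cap\Z^m$. If $\rho$ is differentiable at $y$,
then the linear form $d_y\rho$ has integer coefficients, and $\rho(y)=d_y\rho(y)$.
\end{lem}

\begin{proof}
Choose $y_l\in\Z^m$ with $y_l-ly$ bounded. By homogeneity and differentiability at
$y$, the integers $\rho(y_l+e_i)-\rho(y_l)$ converge to $\partial_i\rho(y)$ as
$l\to\infty$. The last assertion is Euler's identity.
\end{proof}

\section{Some operations on filtrations}\label{Sfilt}

In this section $R$ is a localization of $R_0$. A \emph{filtration} on $R$ is a
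function $\chi\colon R\to\R\cup\{\infty\}$ with $\chi(0)=\infty$, $\chi=0$ on
$k^\times$, and
\[
\chi(f+g)\ge\min\{\chi(f),\chi(g)\},\qquad\chi(fg)\ge\chi(f)+\chi(g).
\]
Its \emph{log discrepancy} $A(\chi)$ is the least $a\in\R$ such that
\begin{equation}\label{estable}
p\,\chi(Cf)\ge\chi(f)-(p-1)a\qquad\text{for all }f\in R,
\end{equation}
or $\infty$ if there is no such $a$. For valuations this agrees with~\eqref{eA}. If
$A(\chi)<\infty$, then $\chi$ is finite on $R\setminus\{0\}$, by~\eqref{esimple}.
The \emph{homogenization} $\hat\chi(f):=\lim_m\chi(f^m)/m$ is a filtration with
$\hat\chi\ge\chi$, see~\cite[\S1.3.2]{BGR}. We call $\chi$ \emph{homogeneous} if
$\hat\chi=\chi$.

\subsection{A maximum principle}

\begin{prop}\label{Pmax}
Suppose that $A(\chi)\le a<\infty$. Then:
\begin{itemize}
\item[(i)] $\hat\chi-\chi$ is bounded on $R\setminus\{0\}$;
\item[(ii)] $A(\hat\chi)\le a$;
\item[(iii)] for each nonzero $f\in R$ there is a valuation $w$ of $K$ such that
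$w\ge\chi$ on $R$, $w(f)=\hat\chi(f)$ and $A(w)\le a$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Since $f=C(x^\theta f^p)$, we have $\chi(f)\ge\chi(f^p)/p-b$ for a constant
$b\ge0$. Iterating gives $\chi\ge\hat\chi-2b$.

(ii) We use an analogue of the conductor. Set
\[
\nu(f):=\inf_{g\ne0}\bigl(\chi(fg)-\hat\chi(g)\bigr).
\]
Then $\hat\chi-4b\le\nu\le\hat\chi$ and $\nu(fg)\ge\nu(f)+\hat\chi(g)$. In particular
$\nu(g^p)\ge p\,\nu(g)$. Since $g\,Cf=C(fg^p)$ and $\hat\chi(g^p)=p\hat\chi(g)$, the
function $\nu$ also satisfies~\eqref{estable}.

Now let $g=Cf\ne0$. From $g^{m+1}=C(fg^{pm})$ we get
\[
p\,\nu(g^{m+1})\ge\nu(fg^{pm})-(p-1)a\ge p\,\nu(g^m)+\hat\chi(f)-(p-1)a.
\]
Sum over $m$ and use $\nu(g^m)=m\hat\chi(g)+O(1)$. This yields
$p\hat\chi(g)\ge\hat\chi(f)-(p-1)a$.

(iii) By (ii) we may assume that $\chi$ is homogeneous. We follow the usual smoothing
procedure~\cite[\S1.3.2]{BGR}. For a homogeneous filtration $\psi$ with $A(\psi)\le a$
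and for $g\ne0$, consider the nondecreasing limit
\[
\psi_g(h):=\lim_m\bigl(\psi(hg^m)-m\psi(g)\bigr).
\]
This is a homogeneous filtration with $\psi_g\ge\psi$ and
$\psi_g(hg)=\psi_g(h)+\psi(g)$. The identity $g^m\,Ch=C(hg^{pm})$ shows that
$A(\psi_g)\le a$.

Let $\Sigma$ be the set of homogeneous filtrations $\psi\ge\chi$ such that
$A(\psi)\le a$ and $\psi(fh)=\chi(f)+\psi(h)$ for all $h$. It contains $\chi_f$, and it
is closed under suprema of chains and under each operation $\psi\mapsto\psi_g$.
By Zorn's Lemma it has a maximal element $w$. Then $w_g=w$ for all $g\ne0$, so $w$ is
multiplicative. It is finite on $R\setminus\{0\}$, and hence extends to a valuation
of $K$.
\end{proof}

Note that if $\chi$ restricts to a valuation on a subfield of $R$, then every
valuation $w\ge\chi$ has the same restriction to that subfield.

\subsection{Relaxing a valuation}\label{Srelax}
Let $R$ be $R_j$ or a ring $R_j[g^{-1}]$, with a degree function
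satisfying~\eqref{edeg} for a constant $\kappa\ge1$. Let $v$ be a valuation of $K$ with
$A(v)<\infty$. For $s\ge0$ define
\[
v_s(f):=\sup\Bigl\{\min_i\bigl(v(f_i)-s\deg f_i\bigr)\Bigm|f=\sum_if_i,\
0\ne f_i\in R\Bigr\}.
\]

\begin{lem}\label{Lrelax}
The function $v_s$ is a filtration, $v-s\deg\le v_s\le v$, and
$A(v_s)\le A(v)+2\kappa s$. For $f\ne0$, the function $s\mapsto\hat v_s(f)$ is
continuous and nonincreasing on $[0,\infty)$, and $(v(f)-\hat v_s(f))/s$ is
nondecreasing for $s>0$.
\end{lem}

\begin{proof}
The first sentence follows by applying $C$ to decompositions and using~\eqref{edeg}.

In a decomposition of $f$, the terms of degree greater than $\deg f$ add up to an
element of degree at most $\deg f$. Merging them does not decrease the minimum. Thus
\begin{equation}\label{elip}
0\le v_s(f)-v_{s'}(f)\le(s'-s)\deg f\qquad\text{for }s\le s'.
\end{equation}

Next let $0<s<s'$, and take a decomposition with
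$\min_i(v(f_i)-s'\deg f_i)=v(f)-r$. The terms with $v(f_i)<v(f)$ have degree at most
$r/s'$, and their sum has value at least $v(f)$. After merging them, every term
satisfies $v(f_i)-s\deg f_i\ge v(f)-rs/s'$. Hence
\begin{equation}\label{econv}
v(f)-v_s(f)\le\frac s{s'}\bigl(v(f)-v_{s'}(f)\bigr).
\end{equation}
Now apply~\eqref{elip} and~\eqref{econv} to the powers of $f$.
\end{proof}

\subsection{Volumes}
Fix a valuation $v$ of $K$ and a subfield $F$. For $f_1,\dots,f_D\in K$ put
\[
[f_1,\dots,f_D]_F:=\sum_{i=1}^D\sup\{v(f_i+g)\mid g\in Ff_1+\dots+Ff_{i-1}\}
\in\R\cup\{\infty\}.
\]
This quantity is at least $\sum v(f_i)$, and it is infinite if the $f_i$ are linearly
dependent over $F$.

It is also symmetric. To exchange two adjacent entries, pass to the quotient by the
preceding ones and use the identity $|f|\dist(g,Ff)=|g|\dist(f,Fg)$, valid for any
ultrametric seminorm. The identity follows from $|g||f-cg|\ge|f|\dist(g,Ff)$. This is
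clear if $|f-cg|\ge|f|$; otherwise $|cg|=|f|$, and the left side equals
$|f||g-f/c|$.

By symmetry, the following inequality, which is obvious in the last entry, holds in
every entry:
\begin{equation}\label{emulti}
\Bigl[\dots,\sum_lc_lg_l,\dots\Bigr]_F\ge
\min_l\bigl(v(c_l)+[\dots,g_l,\dots]_F\bigr)\qquad(c_l\in F).
\end{equation}

Now take $F=F_j\subset R$ and $d=n-j$. Let $\chi\le v$ be a filtration on $R$ that
equals $v$ on $F$. Define $D_F(\chi,r)$ as the supremum of the integers $D$ for which
there exist nonzero $f_1,\dots,f_D\in R$ with
\begin{equation}\label{ecount}
[f_1,\dots,f_D]_F\le\sum_i\chi(f_i)+Dr.
\end{equation}
The \emph{volume} of $\chi$ relative to $v$ is
\[
\vol_F(\chi):=\liminf_{r\to\infty}r^{-d}D_F(\chi,r).
\]

\begin{lem}\label{Lvol}
In the setting of~\S\ref{Srelax}, let $s>0$. Then $D_F(v_s,r)$ is finite for every
$r$, and $\vol_F(v_s)\le2^{d+1}\kappa s^{-d}$.
\end{lem}

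\begin{proof}
Suppose that~\eqref{ecount} holds for $\chi=v_s$. Decompose each $f_i$ into terms $g$
with $v(g)-s\deg g\ge v_s(f_i)-1$. By~\eqref{emulti} we can select one term $g_i$ of
each $f_i$ so that $[g_1,\dots,g_D]_F\le[f_1,\dots,f_D]_F$. The $g_i$ are then linearly
independent, and
\[
\sum v(g_i)\le\sum\bigl(v(g_i)-s\deg g_i\bigr)+D(r+1).
\]
So at least half of them have degree at most $2(r+1)/s$. We conclude by~\eqref{edeg}.
\end{proof}

\subsection{Passing to a fiber}\label{Sfiber}
Let $j<n$, $F=F_j$, $x=x_{j+1}$ and $d=n-j$. Let $u_0$ be a $\Q$-divisorial valuation
of $F$, and let $Q$ be a key of degree $q$. We consider the two cases
\begin{equation}\label{ecases}
(R,g)=(R_j,Q)\qquad\text{and}\qquad(R,g)=(R_j[Q^{-1}],Q^{-1}).
\end{equation}
In both, $R_{j+1}$ is the localization of $R$ at $F[x]\setminus\{0\}$. Fix $t>t_Q$ and
a valuation $v$ of $K$ extending $u:=u_{Q,t}$.

\begin{prop}\label{Pfiber}
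Let $\chi\le v$ be a filtration on $R$, equal to $u_0$ on $F$, with $A(\chi)<\infty$.
Suppose that $\hat\chi(Q)\ge t-\tau$ and $\hat\chi(g)\ge v(g)-\tau'$, where $\tau\ge0$
and $\tau'>0$. Then there is a filtration $\chi'\le v$ on $R_{j+1}$, equal to $u$ on
$F(x)$, such that $\chi'\ge\chi$ on $R$ and
\[
A(\chi')\le A(\chi)+\tau,\qquad
\vol_F(\chi)\ge\frac{q}{2^d\tau'}\vol_{F(x)}(\chi').
\]
\end{prop}

\begin{proof}
Put $a:=A(\chi)$. We first restrict to the disc defined by $Q$, by setting
\[
\chi_1(f):=\sup\Bigl\{\min_l\bigl(\hat\chi(f_l)+lt\bigr)\Bigm|
f=\sum_{l\ge0}f_lQ^l,\ f_l\in R\Bigr\}.
\]
This is a filtration with $\hat\chi\le\chi_1\le v$ and $\chi_1(Q)=t$. If $l=pl'+i$
with $0\le i<p$, then $C(f_lQ^l)=Q^{l'}C(f_lQ^i)$, and Proposition~\ref{Pmax}~(ii) gives
\[
p\bigl(\hat\chi(C(f_lQ^i))+l't\bigr)\ge\hat\chi(f_l)+lt-(p-1)(a+\tau).
\]
Hence $A(\chi_1)\le a+\tau$. By (T1), the valuations provided by
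Proposition~\ref{Pmax}~(iii) for $\chi_1$ dominate $u$ on $F[x]$. Therefore
$\hat\chi_1=u$ on $F[x]$.

We then localize. For $f\in R_{j+1}$ set
\[
\chi'(f):=\sup\{\hat\chi_1(Pf)-u(P)\mid0\ne P\in F[x],\ Pf\in R\}.
\]
The expression in braces does not decrease when $P$ is replaced by a multiple. So
$\chi'$ is a filtration, and we may restrict $P$ to $p$-th powers. This shows that
$A(\chi')\le A(\hat\chi_1)\le a+\tau$. Clearly $\chi'\le v$, $\chi'\ge\chi$ on $R$, and
$\chi'=u$ on $L:=F(x)$.

It remains to compare volumes. Below, $b$ denotes constants independent of $r$ and $D$.
By Proposition~\ref{Pmax}~(i), applied to $\chi$ and to $\chi_1$, each nonzero
$f\in R_{j+1}$ is a sum of terms $cf'$ with $c\in L$, $f'\in R$ and
$u(c)+\chi(f')\ge\chi'(f)-b$. Given $D$ elements satisfying~\eqref{ecount} for
$(\chi',r)$ over $L$, we thus obtain from~\eqref{emulti} elements $f_1,\dots,f_D\in R$
with
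\begin{equation}\label{e1}
[f_1,\dots,f_D]_L\le\sum_i\chi(f_i)+D(r+b).
\end{equation}

Let $m:=\lfloor r/\tau'\rfloor$, and let $P_1,\dots,P_{qm}$ be the elements $x^ig^l$
with $0\le i<q$ and $0\le l<m$. By (T3),
\[
[P_1,\dots,P_{qm}]_F=\sum_{l<m}\bigl([1,x,\dots,x^{q-1}]_F+ql\,v(g)\bigr),
\]
which is finite because $u\in\cT$. On the other hand,
$\chi(x^ig^l)\ge l\hat\chi(g)-b\ge l\,v(g)-r-b$. Hence
\begin{equation}\label{e2}
[P_1,\dots,P_{qm}]_F\le\sum_\alpha\chi(P_\alpha)+qm(r+b).
\end{equation}

Order the products $P_\alpha f_i$ first by $i$ and then by $\alpha$. Adding to
$P_\alpha f_i$ an $F$-linear combination of its predecessors gives an element
$(P_\alpha+P)(f_i+f)$ with $P\in\sum_{\alpha'<\alpha}FP_{\alpha'}$ and
$f\in\sum_{i'<i}Lf_{i'}$. Consequently, by~\eqref{e1} and~\eqref{e2},
\begin{align*}
[(P_\alpha f_i)_{i,\alpha}]_F&\le D\,[P_1,\dots,P_{qm}]_F+qm\,[f_1,\dots,f_D]_L\\
&\le\sum_{i,\alpha}\chi(P_\alpha f_i)+qmD(2r+b).
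\end{align*}
Thus $D_F(\chi,2r+b)\ge q\lfloor r/\tau'\rfloor D_L(\chi',r)$. Divide by $(2r)^d$ and
let $r\to\infty$.
\end{proof}

\section{Proof of Theorem B}\label{Sproof}

Fix a chart $H$ of complexity at most $\kappa$. For
$z=(z_0,(z_h)_{h\in H})\in\R\times\R^H$ and a filtration $\chi$ on a localization of
$R_0$, define
\[
\Phi_z(\chi):=\max_{h\in H}\max\{A(\chi)-z_0,\ z_h-\chi(h),\ -z_h-\chi(h^{-1})\}.
\]
For a valuation $w$ this is the largest of the numbers $A(w)-z_0$ and $|w(h)-z_h|$.
Proposition~\ref{Pmax}~(iii), with $a=A(\chi)$, produces valuations with
$\Phi_z(w)\le\Phi_z(\chi)$. By Lemma~\ref{Lrelax}, we have
$\Phi_z(v_s)\le\Phi_z(v)+2\kappa s$.

For every $r$, the set of valuations of $K$ with $\Phi_z\le r$ is \emph{compact}.
Indeed, these valuations are pointwise bounded below on $R_0$. Any limit of them in
$(\R\cup\{\infty\})^{R_0}$ is a multiplicative filtration with $\Phi_z\le r$, and hence
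a valuation by~\eqref{esimple}.

\subsection{The inductive statement}
Let $u_0$ be a $\Q$-divisorial valuation of $F_j$. It has a $\Q$-divisorial extension
to $K$. By compactness, $\Phi_z$ therefore attains a finite minimum $\rho(u_0,z)$ on
the set of extensions of $u_0$ to $K$.

\begin{prop}\label{Pind}
For $0\le j\le n$ there is an integer $N_j\ge1$, depending only on $p$, $n$ and
$\kappa$, such that the following hold for every $\Q$-divisorial valuation $u_0$ of
$F_j$ and every rational $z$. Write $\rho=\rho(u_0,z)$.
\begin{itemize}
\item[(a)] If a nonzero cyclic group $\Lambda\subset\Q$ contains the value group of
$u_0$ and the coordinates of $z$, then $\rho\in N_j^{-1}\Lambda$.
\item[(b)] There exist a $\Q$-divisorial extension $v$ of $u_0$ to $K$ with
$\Phi_z(v)=\rho$, a finite set $T\subset R_j\setminus\{0\}$, and $\e>0$, with the
following property. Let $0<\eta\le\e$, and let $\chi\le v$ be a filtration on $R_j$,
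equal to $u_0$ on $F_j$, such that $\Phi_z(\chi)\le\rho+\eta$ and $\chi\ge v-\e$ on
$T$. Then
\[
\vol_{F_j}(\chi)\ge N_j^{-1}\eta^{j-n}.
\]
\end{itemize}
\end{prop}

Part (b) says that a filtration which almost minimizes $\Phi_z$ cannot be much smaller
than $v$. It is needed only to run the induction.

We argue by descending induction on $j$. If $j=n$, then $R_n=K$ and
$[K:F_n]\le\kappa$. Every extension of $u_0$ is $\Q$-divisorial with ramification index
at most $\kappa$, which gives (a). For (b), the element $f_1=1$ shows that the volume
is at least $1$.

From now on, let $j<n$ and assume the result for $j+1$, with $N:=N_{j+1}$. Put $F=F_j$,
$x=x_{j+1}$ and $d=n-j$. Fix $u_0$, $z$ and $\Lambda$, and write $\Phi=\Phi_z$. For
$u\in\cT$ define
\[
\Psi(u):=\inf\{\Phi(w)\mid w\text{ extends }u\}\in\R\cup\{\infty\}.
\]
By compactness, the infimum is attained and $\Psi$ is lower semicontinuous. By
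Lemma~\ref{Lizumi}, we have $\rho=\min_\cT\Psi$. The inductive assumption and (T3) give
\begin{equation}\label{eint}
\Psi(u_{Q,t})\in N^{-1}(\Lambda+\Gamma_Q+\Z t)\qquad\text{for rational }t\ge t_Q.
\end{equation}

\subsection{Moving the base point}

\begin{lem}\label{Lmove}
Let $Q$ be a key, let $(R,g)$ be as in~\eqref{ecases}, and let $\kappa'$ be the constant
in~\eqref{edeg} for $R$. Let $v$ be an extension of $u_0$ with $\Phi(v)<\infty$. If
\[
\hat v_s(g)\le u_{Q,t'}(g)<v(g),
\]
then $u_{Q,t'}$ has an extension $w\ge v_s$ with $\Phi(w)\le\Phi(v)+2\kappa's$.
\end{lem}

\begin{proof}
By Lemma~\ref{Lrelax}, there is a least $s_0\in(0,s]$ with
$\hat v_{s_0}(g)=u_{Q,t'}(g)$. For $s'<s_0$, Proposition~\ref{Pmax} gives a valuation
$w_{s'}\ge v_{s'}\ge v_s$ such that $w_{s'}(g)=\hat v_{s'}(g)$ and
$\Phi(w_{s'})\le\Phi(v)+2\kappa's$. As $s'$ increases to $s_0$, we have
$w_{s'}(Q)\to t'$ and $w_{s'}(Q)\ne t'$. By (T1), any cluster point $w$ of these
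valuations extends $u_{Q,t'}$.
\end{proof}

\begin{lem}\label{Lapprox}
Every $u\in\cT$ with $\Psi(u)<\infty$ is a limit of rational points $u_i\le u$ with
$\limsup\Psi(u_i)\le\Psi(u)$.
\end{lem}

\begin{proof}
Choose an extension $v$ of $u$ with $\Phi(v)=\Psi(u)$. Fix $s>0$, and form $v_s$ on
$R_j$. We claim that $\hat v_s(Q)<u(Q)$ for some key $Q$.

Suppose not. By (T1) and (T2), every valuation $w\ge v_s$ with $A(w)<\infty$ then
dominates $u$ on $F[x]$. Proposition~\ref{Pmax} gives a constant $b$ with $v_s\ge u-b$
on $F[x]$. For each $i$, choose a monic polynomial $P_i$ of degree $i$ whose value is
within $1$ of the supremum of $u$ on such polynomials. Then $P_0,\dots,P_{D-1}$
satisfy~\eqref{ecount} with $\chi=v_s$ and $r=b+1$, for every $D$. This contradicts
Lemma~\ref{Lvol}, and proves the claim.

Apply Lemma~\ref{Lmove} with a rational $t'\in[\hat v_s(Q),u(Q))$. The point
$u':=u_{Q,t'}$ satisfies $\Psi(u')\le\Psi(u)+2\kappa s$ and
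$u(P)-s\deg P\le u'(P)\le u(P)$ for all $P\in F[x]$. Now let $s\to0$.
\end{proof}

\subsection{Bounding Lipschitz constants}
The next proposition is the main estimate.

\begin{prop}\label{Plip}
There are positive numbers $L^-(q)$ and $L^+(q)$, depending only on $p$, $n$, $\kappa$
and $q$, with $L^-(q)\to0$ as $q\to\infty$, such that the following holds. If $Q$ is a
key of degree $q$ and $t>t_Q$ is rational, then
\[
\Psi(u_{Q,t'})-\Psi(u_{Q,t})\le
\begin{cases}
L^-(q)(t-t')&\text{for }t'<t,\\
L^+(q)(t'-t)&\text{for }t'>t.
\end{cases}
\]
\end{prop}

\begin{proof}
Let $u=u_{Q,t}$. Take $v$, $T$ and $\e$ from part (b) of the inductive assumption for
$u$. Use the first case of~\eqref{ecases} if $t'<t$, and the second if $t'>t$. The
constant $\kappa'$ of $R$ equals $\kappa$ in the first case. In the second, it depends
only on $p$, $n$, $\kappa$ and $q$, by Lemma~\ref{Lchart}. For $s>0$ put
\[
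\sigma:=\frac{v(g)-\hat v_s(g)}s,\qquad\tau:=t-\hat v_s(Q)\le qs.
\]

Apply Proposition~\ref{Pfiber} to $\chi=v_s$, with any $\tau'>\sigma s$. The resulting
filtration $\chi'$ satisfies $\Phi(\chi')\le\Psi(u)+2\kappa's+\tau$. Write each element
of $T$ as $f/P$ with $f\in R_j$ and $P\in F[x]$. Then
$\chi'(f/P)\ge v(f/P)-s\deg f$. So for small $s$ the inductive assumption applies to
$\chi'$, with $\eta=2\kappa's+\tau$. Together with Lemma~\ref{Lvol}, it gives
\[
2^{d+1}\kappa's^{-d}\ge\vol_F(v_s)\ge\frac q{2^d\tau'}\cdot
\frac1{N(2\kappa's+\tau)^{d-1}}.
\]
Letting $\tau'$ decrease to $\sigma s$, we find
\begin{equation}\label{espeed}
\sigma\,(2\kappa'+\tau/s)^{d-1}\ge\frac q{2^{2d+1}\kappa'N}.
\end{equation}

In the first case $\kappa'=\kappa$ and $\tau/s=\sigma$. Hence~\eqref{espeed} gives
$\sigma\ge\sigma^-(q)>0$, where $\sigma^-(q)\to\infty$ as $q\to\infty$. In the second
case $\tau/s\le q$, and we get $\sigma\ge\sigma^+(q)>0$. We have proved these bounds for
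small $s$. Since $\sigma$ is nondecreasing in $s$ by Lemma~\ref{Lrelax}, they hold for
all $s>0$.

We can therefore apply Lemma~\ref{Lmove} with $s=|t-t'|/\sigma^\pm(q)$. This proves the
proposition with $L^\pm(q)=2\kappa'/\sigma^\pm(q)$.
\end{proof}

\subsection{Bounding the degree}
Choose $q_0\ge1$, depending only on $p$, $n$ and $\kappa$, such that $L^-(q)<1/N$ for
all $q>q_0$.

\begin{lem}\label{Ldeg}
For each $u\in\cT$ there is a largest point $u^*\le u$ with $q(u^*)\le q_0$, and
$\Psi(u^*)\le\Psi(u)$.
\end{lem}

\begin{proof}
We may assume that $q(u)>q_0$. Suppose first that $u$ is rational, and write
$u=u_{Q,t}$ with $\deg Q=q(u)$. Let $\gamma>0$ generate the group
$\Lambda+\Gamma_Q+\Z t+\Z t_Q$. If $t_1\in\gamma\Z$ and $t_Q<t_1\le t$, then
\[
\Psi(u_{Q,t_1-\gamma})-\Psi(u_{Q,t_1})
\]
belongs to $(\gamma/N)\Z$ by~\eqref{eint}, and is less than $\gamma/N$ by
Proposition~\ref{Plip}. It is therefore nonpositive. Summing gives
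$\Psi(u_{Q,t_Q})\le\Psi(u)$. By (T3), we have $q(u_{Q,t_Q})<q(u)$, while $q=q(u)$ at all
points strictly between $u_{Q,t_Q}$ and $u$. We conclude by induction on $q(u)$.

In general, (T2) and (T3) provide a rational point $u'\le u$ with $q(u')>q_0$, and we
take $u^*:=(u')^*<u$. Suppose $\Psi(u)<\infty$. The points $u_i$ of Lemma~\ref{Lapprox}
lie between $u^*$ and $u$ for large $i$. Hence $u_i^*=u^*$ and
$\Psi(u^*)\le\Psi(u_i)$, and we let $i\to\infty$.
\end{proof}

\subsection{End of the induction}
The set $\{\Psi=\rho\}$ is compact, so it has a minimal element $u$. By
Lemma~\ref{Ldeg} we have $q(u)\le q_0$. Write $u=u_{Q,t}$ with $\deg Q=q(u)$, so that
$t>t_Q$, and put
\[
\psi(t'):=\Psi(u_{Q,t'})\qquad\text{for }t'>t_Q.
\]
Let $L$ be the least integer that bounds all $L^\pm(q)$ with $q\le q_0$. By
Proposition~\ref{Plip}, the function $\psi$ is $L$-Lipschitz on rational numbers. At an
irrational number, $\psi$ is at most the continuous extension by lower semicontinuity,
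and at least this extension by Lemma~\ref{Lapprox}. So $\psi$ is $L$-Lipschitz.

\begin{proof}[Proof of (a)]
Let $\gamma>0$ generate $\Lambda+\Gamma_Q$; then $\gamma\in(q_0!)^{-1}\Lambda$.
By~\eqref{eint}, Lemma~\ref{Lint} applies to the function
$(y_1,y_2)\mapsto Ny_2\psi(\gamma y_1/y_2)/\gamma$, where $y_2>0$. Hence for almost
every $t'$ there are integers $m$ and $l$ such that
\[
N\psi(t')=mt'+l\gamma,\qquad|m|\le NL.
\]
These equations define a locally finite family of lines. By continuity, their union
contains the whole graph of $\psi$. Thus $\psi$ is piecewise affine, with slopes in
$N^{-1}\Z$ and break points in $(\gamma/(2NL)!)\Z$.

Now $\psi\ge\rho=\psi(t)$, and the minimality of $u$ gives $\psi(t')>\rho$ for $t'<t$.
So $t$ is a break point, and the slope of $\psi$ just to the left of $t$ is at most
$-1/N$. In particular $t$ is rational, and~\eqref{eint} shows that
$N\,q_0!\,(2NL)!\,\rho\in\Lambda$.
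\end{proof}

\begin{proof}[Proof of (b)]
Choose $\delta>0$ so small that $t-\delta>t_Q$, that $\psi$ is affine on
$[t-\delta,t]$, and that $[t-\delta,t)$ does not meet the discrete set
$(q_0!)^{-1}\Gamma_0$. We claim that every extension $w$ of $u_0$ with
$t':=w(Q)\in[t-\delta,t)$ satisfies
\begin{equation}\label{egrowth}
\Phi(w)\ge\rho+(t-t')/N.
\end{equation}
We may assume $\Phi(w)<\infty$. Let $u'\in\cT$ be the restriction of $w$. Then
$u_{Q,t'}\le(u')^*\le u'$, and by Lemma~\ref{Ldeg} it suffices to show that
$(u')^*=u_{Q,t'}$. Otherwise, write $(u')^*=u_{Q',t''}$ with $\deg Q'\le q_0$ and
$t''>t_{Q'}$. The function $y\mapsto u_{Q',y}(Q)$ is then equal to $t'$ on an interval
ending at $t''$. By (T3) this forces
$t'\in\Gamma_{Q'}\subset(q_0!)^{-1}\Gamma_0$, contrary to the choice of $\delta$. This
proves~\eqref{egrowth}.

Take $v$, $T'$ and $\e'$ from the inductive assumption for the rational point $u$. Write
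the elements of $T'$ as $f/P$ with $f\in R_j$ and $P\in F[x]$. Let $T$ consist of $Q$
and these numerators $f$, and set $\e:=\min\{\delta,\e'/(N+1)\}$.

Let $\chi$ and $\eta$ be as in (b). Proposition~\ref{Pmax} gives an extension $w$ of
$u_0$ with $\Phi(w)\le\rho+\eta$ and $w(Q)=\hat\chi(Q)\ge t-\delta$.
By~\eqref{egrowth}, we get $\hat\chi(Q)\ge t-N\eta$. Apply Proposition~\ref{Pfiber}
with $g=Q$ and $\tau=\tau'=N\eta$. The resulting filtration satisfies
$\Phi(\chi')\le\Psi(u)+(N+1)\eta$ and $\chi'\ge v-\e'$ on $T'$. Hence
\[
\vol_F(\chi)\ge\frac1{2^dN\eta}\cdot\frac1{N((N+1)\eta)^{d-1}}.
\]
So both (a) and (b) hold with $N_j:=2^dN^2(N+1)^{d-1}q_0!\,(2NL)!$.
\end{proof}

\subsection{Conclusion}
For $0\le j\le n$, let $\cP_j(H)\subset\R\times\R^H$ be the set of $z$ such that
$\Phi_z(v)=0$ for some valuation $v$ that is trivial on $F_j$. This equation means that
$A(v)\le z_0$ and $v(h)=z_h$ for all $h\in H$.

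\begin{thm}\label{Tprecise}
The set $\cP_j(H)$ is a finite union of rational polyhedral cones. Each of its rational
points comes from a $\Q$-divisorial valuation that is trivial on $F_j$. For given $p$,
$n$ and $\kappa$, only finitely many sets $\cP_j(H)$ occur.
\end{thm}

\begin{proof}
Let $u_0$ be the trivial valuation of $F_j$, and put $\rho(z):=\rho(u_0,z)$. This
function is positively homogeneous and $1$-Lipschitz for the sup norm, and
$\cP_j(H)=\rho^{-1}(0)$. By Proposition~\ref{Pind}~(a), the function $N_j\rho$ takes
integer values at integer points.

By Rademacher's Theorem and Lemma~\ref{Lint}, at almost every point $N_j\rho$ agrees
with one of the finitely many integral linear forms whose coefficients are bounded by
$N_j$. By continuity this holds at every point. Hence $N_j\rho$ coincides with one of
these forms on each cone of the hyperplane arrangement defined by their differences.
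This proves the first and last assertions. The second follows from
Proposition~\ref{Pind}~(b).
\end{proof}

To obtain Theorem~B, choose a chart containing $h_1,\dots,h_m$ and $J:=\omega/dx$. Then
$\cP$ is the image of $\cP_0(H)$ under $z\mapsto(z_0+z_J,z_{h_1},\dots,z_{h_m})$, and
every rational point of $\cP$ lifts to a rational point of $\cP_0(H)$. \qed

\medskip
Using $\cP_j(H)$ in the same way, we see that Theorem~B also holds for valuations that
are trivial on a subfield generated by part of a separating transcendence basis. We call
this the \emph{relative form} of Theorem~B.

\section{Consequences of Theorem B}\label{Scons}

\subsection{Proof of Theorem A}\label{SthmA}
We may assume that $\dim X=n\ge1$ and, using a finite open cover, that $X$ is affine and
$\cO_X(m(K_X+\Delta))$ is generated by a form $g\,dx^{\otimes m}$. Then
$A_{X,\Delta}(E)=A(\ord_E)+\ord_E(g)/m$. Choose a chart $H$ containing $g$, generators
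of each $\fa_i$, and nonconstant generators $y_l$ of the algebra $\cO(X)$.

For a divisor $E$, put $z(E):=(A(\ord_E),(\ord_E h)_{h\in H})$. We have $z(E)\ne0$.
Indeed, if all $\ord_E(h)$ vanish, then $E$ is centered on the smooth variety
$\Spec R_0$, where $dx$ is regular, and so $A(\ord_E)\ge1$. Moreover
$a_\lambda(E)=\ell_\lambda(z(E))$, where
\[
\ell_\lambda(z):=z_0+\frac{z_g}m-\sum_i\lambda_i\min\{z_f\mid f\text{ a chosen generator
of }\fa_i\}.
\]
If all $z_{y_l}$ are nonnegative, every valuation in the compact set
$V_z:=\{\Phi_z=0\}$ has a center on $X$. Let $Z_z$ be the union of these centers.

\smallskip
\emph{Step 1. The set $Z_z$ is closed. If $z$ is rational, each irreducible component of
$Z_z$ is the center of a $\Q$-divisorial valuation in $V_z$.}

Let $\zeta\notin Z_z$ be a scheme-theoretic point. Each $v\in V_z$ is positive on some
$f\in\cO(X)$ with $f(\zeta)\ne0$. By compactness, a product of finitely many such $f$
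works for all $v$. Thus $Z_z$ is closed.

The generic point of a component $W$ of $Z_z$ lies in the center of some $v\in V_z$, so
this center is $W$. General linear combinations $x_1',\dots,x_n'$ of the $y_l$ form a
separating transcendence basis, and the first $j=\dim W$ of them are algebraically
independent on $W$. Hence $v$ is trivial on $F':=k(x_1',\dots,x_j')$.

Apply the relative form of Theorem~B to $F'$, to $\omega=dx$, and to $H$ together with
generators of the ideal $I_W$. The points that lie above $z$ and have positive
coordinates on these generators form a nonempty, relatively open subset of a finite
union of rational polyhedra. One of them is therefore rational. We get a $\Q$-divisorial
valuation in $V_z$ that is positive on $I_W$ and trivial on $F'$. Its center lies in $W$
and has dimension at least $j$, so it equals $W$.

\smallskip
\emph{Step 2.} For a closed point $\xi$, let $\cP_\xi$ be the closure of the set of $z$
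such that some valuation in $V_z$ has center $\{\xi\}$. \emph{The sets $\cP_\xi$ are
finite unions of rational polyhedral cones, and only finitely many of them occur.}

By Lemma~\ref{Lchart}, the charts $H_\xi$ obtained by adding the functions
$y_l-y_l(\xi)$ to $H$ have bounded complexity. The set $\cP_\xi$ is the closure of the
projection of the part of $\cP_0(H_\xi)$ where the new coordinates are positive. The
claim now follows from Theorem~\ref{Tprecise}.

\smallskip
\emph{Step 3. If $z\in\cP_\xi$, then $\xi\in Z_z$. If $\xi\in c_X(E)$, then
$z(E)\in\cP_\xi$.}

The first assertion holds by compactness, because a limit of valuations centered at
$\xi$ vanishes on $\cO(X)\setminus\fm_\xi$.

For the second, we may assume $c_X(E)\ne\{\xi\}$. Realize $E$ on a normal variety $Y$,
proper and birational over $X$, on which $\fm_\xi$ becomes invertible. Then $E$ contains
a point $y$ of codimension two in $Y$ lying over $\xi$. We apply embedded resolution to
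the \emph{two-dimensional} excellent scheme $\Spec\cO_{Y,y}$, see~\cite{Lip}. This
produces a regular point over $y$ at which $E$ meets another divisor $E'$ transversally,
and near which the divisors of $dx$ and of all $h\in H$ are supported on $E+E'$. For
rational $\e>0$, the monomial valuation at this point with weights $(1,\e)$ is centered
at $\xi$ and lies in $V_{z(E)+\e z(E')}$. Let $\e\to0$.

\smallskip
\emph{Step 4.} Choose a complete rational fan such that each $\cP_\xi$ is a union of
cones and each $\ell_\lambda$ is linear on every cone. Consider the primitive generators
$z$ of its rays that lie in some $\cP_\xi$. For each such $z$ and each component of
$Z_z$, choose a valuation as in Step~1. Let $\cE$ be the finite set of divisors
corresponding to the nontrivial valuations so chosen.

Suppose that $\xi\in c_X(E)$ and $a_\lambda(E)<0$ (resp.\ $\le0$). By Step~3, the nonzero
vector $z(E)$ is a positive combination of ray generators that lie in a single cone
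contained in $\cP_\xi$. One of them, say $z$, satisfies $\ell_\lambda(z)<0$ (resp.\
$\le0$). By Step~3 again, $\xi\in Z_z$. So one of the chosen valuations $v\in V_z$ has a
center containing $\xi$.

This valuation is not trivial, since otherwise $z=(z_0,0)$ with
$\ell_\lambda(z)=z_0>0$. Thus $v=t\ord_{E'}$ with $E'\in\cE$ and $t>0$, and
$t\,a_\lambda(E')\le\ell_\lambda(z)$. This proves the first part of Theorem~A. It implies
that the infimum defining $\lct_\xi(\fa)$ may be taken over $\cE$, which gives the second
part. \qed

\subsection{Proof of Corollaries C and D}
By Theorem~A, the non-lc locus and the non-klt locus are finite unions of centers of
divisors in $\cE$. Likewise, $\lct_\xi(\fa)$ is the minimum of finitely many constants,
taken over those $E\in\cE$ whose center contains $\xi$. This gives the first two
assertions of Corollary~C.

For nonzero $f\in k[x_1,\dots,x_n]$ of bounded degree, the charts
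$H=\{x_1,\dots,x_n,f\}$ have bounded complexity, by Lemma~\ref{Lchart}. By Step~3
of~\S\ref{SthmA}, the threshold $\lct_0(f)$ can be computed using divisors centered at
$0$. Hence it is the infimum of $z_0/z_f$ on the part of $\cP_0(H)$ where $z_f$ and all
$z_{x_i}$ are positive. By Theorem~\ref{Tprecise} it takes finitely many values, and
translation reduces any other point to the origin.

For Corollary~D, it suffices to show that the ideal sheaf $\cJ$ is quasicoherent. Let $U$
be affine, and let $f,g\in\cO(U)$ be nonzero with $f\in\cJ(U\setminus\{g=0\})$. We must
show that $g^mf\in\cJ(U)$ for some $m$. Apply Theorem~A on $U$ to the ideals
$\fa_1,\dots,\fa_s,(f),(g)$, recalling that negative exponents are allowed. It then
suffices to check that
\[
a_\lambda(E)+\ord_E(f)+m\ord_E(g)>0
\]
for finitely many $E$ that do not depend on $m$. This holds by assumption if
$\ord_E(g)=0$, and for all large $m$ otherwise. \qed

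\subsection{Proof of Corollary E}
We may assume that $X$ is affine and that $\cO_X(m(K_X+\Delta))$ is trivial. Choose a
finite separable morphism $\pi=(x_1,\dots,x_n)\colon X\to\mathbf A^n$ sending $0$ to the
origin. Let $v=\ord_E$, where $c_X(E)=\{0\}$.

First, $A(v)=A_{X,\Delta}(E)-v(g)/m$ for a fixed rational function $g$. Let $g'\in\cO(X)$
be a denominator of $g$. Since $(X,\Delta)$ is klt at $0$, Theorem~A shows that
$(X,\Delta,(g')^\e)$ is lc at $0$ for some $\e>0$. Thus
$-v(g)\le v(g')\le A_{X,\Delta}(E)/\e$, and
\begin{equation}\label{eE1}
A(v)\le B_1A_{X,\Delta}(E)
\end{equation}
with $B_1$ independent of $E$.

Second, let $P\in k[x_1,\dots,x_n]$ vanish to order $\mu\ge1$ at the origin, and put
$l:=\lfloor(p^e-1)/\mu\rfloor$. Then $P^l$ contains a monomial of degree less than $p^e$.
So $C^e(x^\beta P^l)$ is nonzero at the origin for some $\beta\ge0$.
Iterating~\eqref{estable} gives $0\ge l\,v(P)-(p^e-1)A(v)$. Letting $e\to\infty$, we get
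\begin{equation}\label{eE2}
v(P)\le\mu\,A(v).
\end{equation}

Finally, let $0\ne f\in\fm_0$. After changing $f$ by an element of a high power of
$\fm_0$, which affects neither $v(f)$ nor $\ord_0(f)$, we may assume that $f\in\cO(X)$
and that $f$ is nonzero at the other points of $\pi^{-1}(0)$. Its norm $P$ is divisible
by $f$ in $\cO(X)$, so $v(f)\le v(P)$.

The order $\mu$ of $P$ at the origin equals $\sum n_iw_i(f)$. Here the $w_i$ are the
finitely many extensions to $K$ of the order of vanishing at the origin of $\mathbf A^n$,
and the $n_i$ are their local degrees. The $w_i$ are divisorial, and only those centered
at $0$ contribute. Izumi's Theorem, valid in all characteristics~\cite{Rees,HS}, states
that each divisorial valuation centered at the normal point $0$ is bounded by a constant
multiple of $\ord_0$. Hence $\mu\le B_2\ord_0(f)$, with $B_2$ independent of $f$ and $E$.
Combining this with~\eqref{eE1} and~\eqref{eE2} proves Corollary~E. \qed

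\begin{thebibliography}{BMS08}

\bibitem[BG84]{BG} R.~Bieri and J.~R.~J.~Groves.
\emph{The geometry of the set of characters induced by valuations}.
J. Reine Angew. Math. \textbf{347} (1984).

\bibitem[Bli13]{Bli} M.~Blickle.
\emph{Test ideals via algebras of $p^{-e}$-linear maps}.
J. Algebraic Geom. \textbf{22} (2013).

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith.
\emph{Discreteness and rationality of $F$-thresholds}.
Michigan Math. J. \textbf{57} (2008).

\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert.
\emph{Non-Archimedean analysis}. Springer, 1984.

\bibitem[BFJ12]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson.
\emph{A refinement of Izumi's Theorem}. arXiv:1209.4104.

\bibitem[Can17]{Can} E.~Canton.
\emph{Berkovich log discrepancies in positive characteristic}. arXiv:1711.03002.

\bibitem[CP08]{CP} V.~Cossart and O.~Piltant.
\emph{Resolution of singularities of threefolds in positive characteristic, I and II}.
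J. Algebra \textbf{320} (2008) and \textbf{321} (2009).

\bibitem[Hu26]{Hu} Y.~Hu.
\emph{Introduction to universal equations and characteristic-free resolution}.
arXiv:2608.10272.

\bibitem[HS01]{HS} R.~H\"ubl and I.~Swanson.
\emph{Discrete valuations centered on local domains}.
J. Pure Appl. Algebra \textbf{161} (2001).

\bibitem[Ish24]{Ish} S.~Ishii.
\emph{Liftings of ideals in positive characteristic to those in characteristic zero:
low dimension}. arXiv:2410.15291.

\bibitem[Jon15]{Jon} M.~Jonsson.
\emph{Dynamics on Berkovich spaces in low dimensions}.
In Lecture Notes in Math. \textbf{2119}, Springer, 2015.

\bibitem[Ked11]{Ked} K.~S.~Kedlaya.
\emph{Semistable reduction for overconvergent $F$-isocrystals, IV}.
Compos. Math. \textbf{147} (2011).

\bibitem[KT09]{KT} K.~S.~Kedlaya and P.~Tynan.
\emph{Detecting integral polyhedral functions}.
Confluentes Math. \textbf{1} (2009).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori.
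\emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem[Li18]{Li} C.~Li.
\emph{Minimizing normalized volumes of valuations}. Math. Z. \textbf{289} (2018).

\bibitem[Lip78]{Lip} J.~Lipman.
\emph{Desingularization of two-dimensional schemes}. Ann. of Math. \textbf{107} (1978).

\bibitem[Mac36]{Mac} S.~MacLane.
\emph{A construction for absolute values in polynomial rings}.
Trans. Amer. Math. Soc. \textbf{40} (1936).

\bibitem[Ree89]{Rees} D.~Rees.
\emph{Izumi's theorem}. In Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem[R\"ut14]{Rut} J.~R\"uth.
\emph{Models of curves and valuations}. Thesis, Universit\"at Ulm, 2014.

\bibitem[Tia26]{Tian} C.~Tian.
\emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers
and exceptional-history descent}. arXiv:2608.20066.

\bibitem[XZ21]{XZ} C.~Xu and Z.~Zhuang.
\emph{Uniqueness of the minimizer of the normalized volume function}.
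Camb. J. Math. \textbf{9} (2021).

\bibitem[Zhu13]{Zhu} Z.~Zhu.
\emph{Log canonical thresholds in positive characteristic}. arXiv:1308.5445.

\end{thebibliography}

\end{document}
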